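\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\md}{\mathcal{M}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Localization of interfaces in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
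We prove the analogue for random surfaces of the ``favorite region'' conjecture for directed polymers. Our main model is the $\R^n$-valued planar Gaussian free field in a stationary Gaussian environment. For every $n$ and every positive disorder strength, the quenched law of the height at each site is tight around a random favorite point, uniformly in the domain. Its mean square deviation truncated at level $K$ has order $\log K$, which identifies the tail exponent $2$ predicted by droplet theory. At weak disorder we find the limiting quenched density. We also prove localization at every temperature, in general i.i.d.\ environments, for Lipschitz, solid-on-solid and discrete Gaussian interfaces of dimension at least two, and for planar self-avoiding paths with an arbitrary reference law. No exact solvability is used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

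An interface in a random medium fluctuates for two reasons: the medium varies from sample to sample, and in a fixed sample there is thermal noise. The favorite region conjecture for directed polymers says that under strong disorder the second effect is of order one. Given the environment, each point of the polymer should lie in a single window of bounded size, although the window itself is random and far away.

Comets and Nguyen \cite{CN} proved this for the endpoint and midpoint of the stationary log-gamma polymer. Das and Zhu \cite{DZ}, whose work is our starting point, proved it along the whole path of the continuum directed random polymer and identified the limiting density. Both models are exactly solvable. For general polymers, favorite sites were found in \cite{CH,CSY}, and Bates and Chatterjee \cite{BC} obtained a favorite region for the endpoint at a positive density of times. Positive overlap of entire paths was established in \cite{Cha19,Bat} and recently, throughout strong disorder, by Li, Sun, Wei and Zhang \cite{LSWZ}.

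Directed polymers were introduced by Huse and Henley \cite{HH} to describe domain walls in impure magnets. In a three-dimensional magnet these walls are surfaces, which have no time direction and no known solvable version. In this paper we show that such surfaces have favorite regions at every temperature, and for the harmonic surface we determine the exponent governing escapes from them. To our knowledge, tightness of thermal fluctuations at all temperatures was not previously known for any of these surface models.

\subsection{From directed polymers to random interfaces}
A $d$-dimensional manifold with $n$ transverse directions is a function $\varphi$ from a finite set $\Lambda\subset\Z^d$ to $\R^n$ or $\Z^n$. Given a reference law $P_0$, independent random potentials $(V_y)_{y\in\Lambda}$ and $\beta>0$, its quenched law is
\begin{equation}\label{e:gibbs}
\mu(d\varphi)=\frac1Z\exp\Big(\beta\sum_{y\in\Lambda}V_y(\varphi_y)\Big)P_0(d\varphi).
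\end{equation}
Directed polymers are the case $d=1$. For $d=2$ and $\beta=0$ the heights in a box of side $L$ fluctuate on the scale $\sqrt{\log L}$ in the Gaussian free field. They are also unbounded in the solid-on-solid and discrete Gaussian models at high temperature \cite{FS}.

Disorder increases the total fluctuations. Bovier and K\"ulske \cite{BK} ruled out translation covariant Gibbs states for disordered solid-on-solid surfaces in $d=2$. Dembin, Elboim, Hadas and Peled \cite{DEHP} showed that the ground state of the harmonic surface has height between $L^{2/(4+n)}$ and $L^{1/2}$. At positive temperature, Ben Arous and Kivimae \cite{BAK} computed the free energy as $n\to\infty$ with the domain fixed.

At first sight disorder does not affect the thermal fluctuations at all. By the statistical tilt symmetry of Schulz, Villain, Br\'ezin and Orland \cite{SVBO}, the averaged thermal variance of the harmonic surface is exactly that of the pure one, so it diverges like $\log L$. The droplet theory of Fisher and Huse \cite{FH} and Hwa and Fisher \cite{HF} (see \cite{BLD} for manifolds) attributes this divergence to rare samples. It predicts that an excitation of lateral size $\ell$ has height $\ell^{\zeta}$ and is thermally active with probability $\ell^{-(2\zeta+d-2)}$, where $\zeta$ is the roughness exponent. When $d=2$ the unknown $\zeta$ cancels, and a thermal displacement larger than $K$ should have probability of order $K^{-2}$.

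\subsection{Summary of Results}
\begin{itemize}[leftmargin=18pt]
\item The harmonic surface localizes at every site, for all $n$ and all $\beta>0$, with tail exponent $2$ (Theorem \ref{t:main}). The favorite surface is itself polynomially rough (Theorem \ref{t:rough}).
\item As $\beta\downarrow0$, the quenched density around the favorite point is asymptotically Gaussian with variance $\frac1{2\pi}\log\frac1\beta$, however large the domain (Theorem \ref{t:profile}).
\item General Gaussian manifolds localize whenever disorder is relevant in the sense of the Harris criterion (Theorem \ref{t:harris}).
\item In general i.i.d.\ environments, lattice manifolds with $n<d$ localize under a gradient bound alone (Theorem \ref{t:lattice}). Planar self-avoiding paths localize along most of their length with no assumption on the reference law (Theorem \ref{t:paths}).
\end{itemize}

\subsection{The models and the main results}
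We write $\Ex$ for the average over the environment. The bracket $\la\cdot\ra$ averages over independent samples $\varphi,\varphi'$ from $\mu$, and $\Q(\cdot)=\Ex\la\ind\{\cdot\}\ra$. The \emph{favorite point} $\md_x$ is the coordinatewise median of $\varphi_x$ under $\mu$ (the smallest one in case of ties). We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the maximum norm, and set $\Box_\ell(x)=\{y:\|y-x\|<\ell\}$.

\begin{definition}[Gaussian manifold]\label{d:gauss}
Let $\Lambda$ be a finite set. Under $P_0$, let the $n$ coordinates of $\varphi\in(\R^n)^\Lambda$ be independent Gaussian vectors with arbitrary means and a common nonsingular covariance matrix $G$. Let the $V_y$ be i.i.d.\ continuous centered Gaussian fields on $\R^n$ with
\[
\Ex V_y(u)V_y(v)=\int\cos(k\cdot(u-v))\,\nu(dk).
\]
Here $\nu$ is a symmetric probability measure which, for some $c_0\in(0,1]$, dominates $c_0$ times Lebesgue measure on $[-c_0,c_0]^n$. We call \eqref{e:gibbs} a \emph{Gaussian manifold}.

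The \emph{harmonic surface} is the case where $\Lambda\subset\Z^2$, the values of $\varphi$ outside $\Lambda$ are fixed arbitrarily, and $P_0$ has density proportional to $\exp(-\frac12\sum|\varphi_y-\varphi_z|^2)$. The sum runs over the edges $\{y,z\}$ that meet $\Lambda$.
\end{definition}

The condition on $\nu$ holds for every continuous integrable covariance with positive integral, including the smoothed white noise of \cite{DEHP}. A temperature in front of the elastic energy can be removed by rescaling the heights.

\begin{theorem}[Pointwise localization and the droplet exponent]\label{t:main}
Fix $n\ge1$ and $\beta>0$. There are $c,C>0$, depending only on $n,\beta,c_0$, with the following property. For every harmonic surface, every $x\in\Lambda$ and every $K\ge1$,
\begin{equation}\label{e:main}
c\log(1+K\wedge L)\le\Ex\big\la|\varphi_x-\md_x|^2\wedge K^2\big\ra\le C\log(1+K\wedge L),
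\end{equation}
where $L=\min_{y\notin\Lambda}\|x-y\|$. In particular,
\begin{equation}\label{e:tail}
\Q(|\varphi_x-\md_x|>K)\le CK^{-2}\log(1+K),
\end{equation}
and for $p>0$ the moment $\Ex\la|\varphi_x-\md_x|^p\ra$ is bounded uniformly in $\Lambda$ and $x$ if and only if $p<2$.
\end{theorem}

\begin{remark}
The middle term of \eqref{e:main} equals $\int_0^K2r\,\Q(|\varphi_x-\md_x|>r)\,dr$. Thus \eqref{e:main} is the law $r^{-2}$, up to constants, on average over logarithmic scales. We do not prove matching bounds at each individual $r$.
\end{remark}

The next two results describe the shape and the position of the favorite region.

\begin{theorem}[Limiting density at weak disorder]\label{t:profile}
Fix $n$ and $\nu$. Let $\beta\downarrow0$, and let $\Lambda$, $x$ and the boundary values of the harmonic surface vary arbitrarily subject to $L\ge\beta^{-2}$. Let $f_x$ be the quenched density of $\varphi_x$, and put $s=(\frac1{2\pi}\log\frac1\beta)^{1/2}$. Then, in probability,
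\[
\int_{\R^n}\Big|s^nf_x(\md_x+sz)-(2\pi)^{-n/2}e^{-|z|^2/2}\Big|\,dz\to0.
\]
\end{theorem}

\begin{theorem}[Roughness of the favorite surface]\label{t:rough}
Fix $n,\nu,\beta$ and $0<\zeta<\frac2{4+n}$. For the harmonic surface on $\Box_{2L}(0)$ with zero boundary values, the fraction of sites $y\in\Box_L(0)$ with $|\md_y|\le L^\zeta$ tends to zero in probability as $L\to\infty$.
\end{theorem}

Theorem \ref{t:rough} is a positive temperature counterpart of the delocalization theorem of \cite{DEHP}, and it rests on the same mechanism. For a general Gaussian manifold put $R(x,y)=G(x,x)+G(y,y)-2G(x,y)$.

\begin{theorem}[Localization under the Harris criterion]\label{t:harris}
Consider a Gaussian manifold and $x\in\Lambda$. Let $a>0$ and $0<\theta<2/n$. Suppose that for every $N\ge1$, either $G(x,x)\le aN^\theta$ or at least $N$ sites $y\in\Lambda$ satisfy $R(x,y)\le aN^\theta$. Then for every $\beta>0$ and $K\ge1$,
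\[
\Q(|\varphi_x-\md_x|>K)\le C(n,\beta,c_0,a,\theta)\,K^{-\frac{2-n\theta}{1+2\theta}}.
\]
\end{theorem}

For a field on $\Z^d$ that is fixed outside $\Lambda$ and has increment variances $O(|x-y|^{2H})$, we may take $\theta=2H/d$. The condition becomes $nH<d$. This is Harris's condition that $\ell^{d-nH}$, the number of contacts of two pure samples in a box of side $\ell$, should diverge.

We now drop all Gaussian assumptions.

\begin{definition}[Lattice models]\label{d:lattice}
Let $(\omega_v)$ be non-constant i.i.d.\ variables, indexed by a countable set, with $\Ex e^{2\beta|\omega_v|}<\infty$. Let $P_0$ be a law on subsets $\Gamma$ of a fixed finite cardinality, and let $\mu(\Gamma)$ be proportional to $\exp(\beta\sum_{v\in\Gamma}\omega_v)P_0(\Gamma)$. A \emph{lattice manifold} is the case $\Gamma=\{(y,\varphi_y):y\in\Lambda\}$, where $\varphi:\Z^d\to\Z^n$ is fixed outside the finite set $\Lambda$.
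\end{definition}

\begin{theorem}[Localization of lattice interfaces]\label{t:lattice}
Fix $1\le n<d$, $\beta>0$, $a\ge1$ and the law of $\omega_v$. There is a constant $C$ such that the following hold for all lattice manifolds and all $K\ge2$.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item If $P_0$-almost surely $\|\varphi_y-\varphi_z\|\le a$ for all neighbors $y,z\in\Z^d$, then for every $x\in\Lambda$,
\[
\Q(\|\varphi_x-\md_x\|>K)\le CK^{-\frac{d-n}2}\sqrt{\log K}.
\]
\item If $\Lambda=\{1,\dots,L\}^d$ and $E_0\exp(a^{-1}\sum\|\varphi_y-\varphi_z\|)\le e^{a|\Lambda|}$, with the sum over edges meeting $\Lambda$, then
\[
\frac1{|\Lambda|}\sum_{x\in\Lambda}\Q(\|\varphi_x-\md_x\|>K)\le CK^{-\frac{d-n}{d+2}}\sqrt{\log K}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (b) applies to $P_0(\varphi)\propto\exp(-J\sum|\varphi_y-\varphi_z|^q)$ for all $J>0$ and $q\ge1$, with boundary values given by any Lipschitz function $\tau:\Z^d\to\Z^n$. Indeed, the term $\varphi=\tau$ shows that the normalizing constant is at least $e^{-C|\Lambda|}$. Keeping only the edges of a spanning forest rooted outside $\Lambda$ gives $\sum_\varphi\exp(-\frac J2\sum|\varphi_y-\varphi_z|)\le e^{C|\Lambda|}$. So the solid-on-solid and discrete Gaussian interfaces localize in every dimension $d\ge2$, at every temperature and tilt.
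\end{remark}

Curves in the plane are borderline for this method, but they can still be reached.

\begin{theorem}[Localization of planar paths]\label{t:paths}
In Definition \ref{d:lattice}, let $\Gamma\subset\Z^2$ be the vertex set of an $N$-step nearest-neighbor self-avoiding path from the origin, with an arbitrary law $P_0$. Then for $K\ge2$,
\[
\Ex\big\la\#\{v\in\Gamma:\operatorname{dist}(v,\Gamma')>K\}\big\ra\le CN(\log K)^{-1/5},
\]
where $C$ depends only on $\beta$ and the law of $\omega_v$.
\end{theorem}

This covers the uniform self-avoiding walk and its stretched and self-interacting versions. For up-right paths it gives a favorite region at all but a small fraction of the points of the directed polymer.

\subsection{Proof Ideas}
Put $\psi=\varphi-\varphi'$. By tilt symmetry, $\psi$ varies by about $\sqrt{\log\ell}$ across a box of side $\ell$. Take $\ell$ to be a large power of $K$. Outside an event of probability $O(K^{-2}\log K)$, two samples at distance $K$ at the center are then nearly parallel across the box. Their free energies should differ by a large random amount, so they should not both be likely. The difficulty is that $\mu$ selects the two sheets after seeing the environment, from a number of candidates that grows with the domain.

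We avoid counting candidates. Instead we measure the free energy gained by adding an independent Gaussian field to the Hamiltonian. For a weak field acting at one site, with correlation length $K$, this gain detects $\Ex\la|\psi_x|^2\wedge K^2\ra$. We spread the field over the box. The environment already contains a large multiple of the spread field, so convexity allows us to raise its amplitude. We then collapse it back to one site. Spreading and collapsing cost only a random linear force, whose gain is known exactly. Finally, at large amplitude the correlation length can be increased at a small cost. Repeating these steps takes us to height scales at which the domain is too small to contribute.

For lattice models we instead average the environment over a neighborhood of a sample. If a second sample tends to be far away, this average is biased upward. The bias is too large to be a fluctuation when $n<d$. This is an argument of Imry--Ma type \cite{IM,AW}, and Chatterjee \cite{Cha19} uses a related comparison along the polymer itself. A second recursion over height scales makes the estimate uniform in the volume.

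\subsection*{Outline}
Section \ref{s:tools} collects the Gaussian tools, and Section \ref{s:scales} contains the main recursion. Theorems \ref{t:main}, \ref{t:profile}, \ref{t:rough} and \ref{t:harris} are proved in Section \ref{s:gauss}. Section \ref{s:lattice} treats the lattice models.

\section{Basic framework and tools}\label{s:tools}

\subsection*{Remark on Notations}
The constants $c,C$ may change from line to line. In Sections \ref{s:tools} and \ref{s:scales} they depend only on $n$ and $c_0$ unless stated otherwise. We always write $\psi=\varphi-\varphi'$, and $E_0$ is expectation under $P_0$. For each coordinate $i$, the definition of a median gives
\begin{equation}\label{e:median}
\Q(|\varphi_x^i-\md_x^i|>r)\le2\Q(|\psi_x^i|>r),\qquad r>0.
\end{equation}
Put $T_x(K)=\Ex\la|\psi_x|^2\wedge K^2\ra$. By \eqref{e:median} and the triangle inequality,
\begin{equation}\label{e:T}
\tfrac14T_x(K)\le\Ex\la|\varphi_x-\md_x|^2\wedge K^2\ra\le2nT_x(K).
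\end{equation}

\subsection{Tilt symmetry and the free field}
Consider a Gaussian manifold. For $v\in(\R^n)^\Lambda$ let $Z(v)=E_0\exp(\beta\sum_yV_y(\varphi_y+v_y))$. Its law does not depend on $v$. By Jensen's inequality $\Ex Z^{\pm1}\le e^{\beta^2|\Lambda|/2}$, so $\log Z$ has all moments. The next lemma is the symmetry of \cite{SVBO}. We let $G$ act on each coordinate separately.

\begin{lemma}
For $h,h'\in(\R^n)^\Lambda$,
\begin{align}
\la e^{h\cdot(\varphi-E_0\varphi)}\ra&=e^{h\cdot Gh/2}\,Z(Gh)/Z(0),\label{e:tilt}\\
\Ex\la(h\cdot\psi)(h'\cdot\psi)\ra&=2\,h\cdot Gh'.\label{e:ward}
\end{align}
\end{lemma}

\begin{proof}
The first identity is the Cameron--Martin formula. The same formula shows that $\mu$ tilted by $e^{th\cdot\varphi}$ is a translate of the quenched measure in a shifted environment. Hence for $p(t)=\log\la e^{th\cdot\varphi}\ra$, the law of the variance $p''(t)$ does not depend on $t$. Taking expectations in
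\[
p(1)+p(-1)=\int_{-1}^1(1-|t|)p''(t)\,dt
\]
gives $h\cdot Gh=\Ex p''(0)=\frac12\Ex\la(h\cdot\psi)^2\ra$. Now polarize.
\end{proof}

For the harmonic surface, extend $G$ by zero outside $\Lambda$. Then $R$ is the effective resistance in $\Z^2$ with $\Lambda^c$ wired to a point. Let $G_\ell$ be the covariance for the domain $\Box_\ell(x)$, with $\ell\ge1$ an integer. Rayleigh monotonicity and the asymptotics of the potential kernel \cite[Chapter 4]{LL} give
\begin{equation}\label{e:green}
R(x,y)\le\tfrac1\pi\log|x-y|+C\quad(x\ne y),\qquad \tfrac14\le G_\ell(x,x)=\tfrac1{2\pi}\log\ell+O(1).
\end{equation}

\subsection{The gain of a Gaussian perturbation}
By a \emph{variogram} we mean a function on $(\R^n)^\Lambda$ of the form
\[
D(\psi)=Q(\psi)+2\int(1-\cos(k\cdot\psi))\,m(dk),
\]
where $Q$ is a nonnegative quadratic form and $m$ is a finite measure of compact support. Let $X_D(\varphi)=h\cdot\varphi+Y(\varphi)$. Here $h$ is a centered Gaussian vector with $\Ex(h\cdot\psi)^2=Q(\psi)$, and $Y$ is a smooth centered stationary Gaussian field with covariance $\int\cos(k\cdot\psi)\,m(dk)$. They are independent of each other and of $V$. Then $\Ex(X_D(\varphi)-X_D(\varphi'))^2=D(\varphi-\varphi')$. The \emph{gain} of $D$ is
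\[
\F(D)=\Ex\log\la e^{X_D(\varphi)}\ra.
\]

\begin{lemma}\label{l:gain}
Let $D,D'$ be variograms.
\begin{enumerate}[label=(\alph*),leftmargin=20pt]
\item For a nonnegative quadratic form $Q$, we have $\F(D+Q)=\F(D)+\frac12E_0Q(\varphi-E_0\varphi)<\infty$.
\item If $D\le D'$ pointwise, then $\F(D)\le\F(D')$.
\item If $D$ is bounded, then $\F(tD)/t\to\frac14\Ex\la D(\psi)\ra$ as $t\downarrow0$.
\item For every $k$ and $t>0$, we have $\F\big(D+t(1-\cos(k\cdot\psi))\big)\le\F(D)+\sqrt t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) it suffices to treat bounded $D$, for which $\F(D)$ is finite by Jensen's inequality. The field $\beta\sum_yV_y(\varphi_y)+X_D(\varphi)$ is stationary on $(\R^n)^\Lambda$. As in \eqref{e:tilt}, adding $h\cdot\varphi$ to it raises the expected logarithm of the partition function by $h\cdot E_0\varphi+\frac12h\cdot Gh$. Averaging over $h$ proves (a).

Part (b) is the Sudakov--Fernique inequality for free energies (see \cite{Cha05}). Fix $V$, restrict $\mu$ to a ball, and put $X_t=\sqrt t\,X_{D'}+\sqrt{1-t}\,X_D$ with independent summands. Gaussian integration by parts gives
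\begin{equation}\label{e:interp}
\frac{d}{dt}\,\Ex_X\log\int e^{X_t}d\mu=\frac14\Ex_X\la(D'-D)(\psi)\ra_t,
\end{equation}
where $\la\cdot\ra_t$ refers to the measure tilted by $e^{X_t}$. Integrate over $t$, let the ball increase using monotone convergence, and average over $V$. For bounded variograms the integrated form of \eqref{e:interp} passes to the whole space. Applying it to the pair $(0,D)$ gives (c) by bounded convergence.

In (d) the added field is $\sqrt{t/2}\,(\xi\cos(k\cdot\varphi)+\xi'\sin(k\cdot\varphi))$ with $\xi,\xi'$ independent standard Gaussians. Its supremum has mean at most $\sqrt t$.
\end{proof}

\section{Comparison across height scales}\label{s:scales}

For $u\in\R^n$, let $g(u)$ be the average of $1-\cos(k\cdot u)$ over $k\in[-c_0,c_0]^n$. Put $b=c_0^2/6$. For all $\delta>0$,
\begin{equation}\label{e:g}
c(|u|^2\wedge1)\le g(u)\le(b|u|^2)\wedge2,\qquad g(u+v)\le(1+\delta)g(u)+(1+\delta^{-1})g(v).
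\end{equation}
The last bound holds because $\sqrt{2g(u)}$ is the $L^2$ norm of $k\mapsto e^{ik\cdot u}-1$, which is subadditive in $u$. The next two lemmas raise the amplitude and the correlation length of a perturbation.

\begin{lemma}[Raising the amplitude]\label{l:amp}
Let $B\subset\Lambda$, $K\ge1$ and $0<S\le c_0^{n+1}\beta^2K^{-n}|B|$. Put $\bar g(\psi)=|B|^{-1}\sum_{y\in B}g(\psi_y/K)$. Then for $0<t\le r$,
\[
\frac{\F(tS\bar g)}t\le(1+r)\frac{\F(rS\bar g)}r.
\]
\end{lemma}

\begin{proof}
The field with variogram $S\bar g$ is $X=\sum_{y\in B}U_y(\varphi_y)$. The $U_y$ are independent, and the spectral measure of each is uniform on $[-c_0/K,c_0/K]^n$ with total mass $S/(2|B|)$. Its density is at most $\beta^2c_0$, so it is dominated by $\beta^2\nu$. Hence $\beta\sum_yV_y(\varphi_y)$ has the law of $H+X$, where $H$ is a stationary Gaussian field independent of $X$.

The function $F(z)=\Ex\log E_0e^{H+zX}$ is convex. Adding an independent copy of $\sqrt t\,X$ changes $z$ from $1$ to $\sqrt{1+t}$, so $\F(tS\bar g)=F(\sqrt{1+t})-F(1)$. Therefore $\F(tS\bar g)/(\sqrt{1+t}-1)$ is nondecreasing in $t$, and it is nonnegative by Lemma \ref{l:gain}(b). To finish, use $\sqrt{1+t}-1\le t/2$ and $\sqrt{1+r}-1\ge r/(2+2r)$.
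\end{proof}

\begin{lemma}[Raising the correlation length]\label{l:coarse}
There is $C_1\ge1$ such that for every linear map $\eta:(\R^n)^\Lambda\to\R^n$, every $t>0$ and every integer $J\ge1$,
\[
\F\big(t\,g(\eta(\psi))\big)\le CJ\sqrt t+\F\big(C_1t\,g(2^{-J}\eta(\psi))\big).
\]
\end{lemma}

\begin{proof}
We claim that, with $C_1$ independent of $J$,
\[
g(u)\le C_1\sum_{j=0}^J\sum_{i=1}^n(1-\cos(2^{-j}u_i))+C_1g(2^{-J}u).
\]
If $\|u\|\le1$, the terms with $j=0$ suffice. If $1<\|u\|\le2^J$, some $2^{-j}|u_i|$ lies in $(\frac12,1]$. If $\|u\|>2^J$, the last term suffices by \eqref{e:g}. This proves the claim, and Lemma \ref{l:gain}(b),(d) complete the proof.
\end{proof}

Fix $x\in\Lambda$ and define
\[
\Phi(K,S)=\sup_{0<t\le S}\frac{\F(t\,g(\psi_x/K))}t.
\]
By \eqref{e:g} and Lemma \ref{l:gain}(a)--(c), for all $S>0$,
\begin{equation}\label{e:Phi}
cK^{-2}T_x(K)\le\Phi(K,S)\le CK^{-2}G(x,x).
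\end{equation}

\begin{proposition}\label{p:main}
Let $0<\theta<2/n$. Let $\rho:(0,\infty)\to(0,\infty)$ satisfy $\rho(rN)\le a_0r^\theta\rho(N)$ for all $r\ge1$ and $N>0$. Suppose that for every $N>0$, either $G(x,x)\le\rho(N)$ or at least $N$ sites $y\in\Lambda$ satisfy $R(x,y)\le\rho(N)$. Then for all $\beta>0$, $K\ge1$ and $S>0$,
\[
\Phi(K,S)\le C(n,c_0,a_0,\theta)\Big(K^{-2}\rho(SK^n\beta^{-2})+S^{-1/2}\Big).
\]
\end{proposition}

\begin{proof}
Put $N=c_0^{-n-1}SK^n\beta^{-2}$.

\step{1} We first show that for some $C_2=C_2(n,c_0)\ge1$ and every integer $J\ge1$,
\begin{equation}\label{e:rec}
\Phi(K,S)\le C_2\Big(K^{-2}\rho(N)+JS^{-1/2}+\Phi(2^JK,4C_1S)\Big).
\end{equation}
If $G(x,x)\le\rho(N)$, this follows from \eqref{e:Phi}. Otherwise choose $B\subset\Lambda$ with $|B|\ge N$ and $R(x,y)\le\rho(N)$ for all $y\in B$. Let $\bar g$ be as in Lemma \ref{l:amp}, and put
\[
g_x(\psi)=g(\psi_x/K),\qquad Q(\psi)=\frac b{K^2|B|}\sum_{y\in B}|\psi_y-\psi_x|^2.
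\]
Then $q:=\frac12E_0Q(\varphi-E_0\varphi)\le CK^{-2}\rho(N)$. By \eqref{e:g},
\[
g_x\le2\bar g+2Q,\qquad \bar g\le2g_x+2Q.
\]
Let $0<t\le S$. We use the first of these inequalities, then Lemma \ref{l:amp} with $r=2$, and then the second. Together with Lemma \ref{l:gain}(a),(b), this gives
\[
\frac{\F(tg_x)}t\le\frac{\F(2t\bar g)}t+2q\le\frac{3\F(2S\bar g)}S+2q\le\frac{3\F(4Sg_x)}S+14q.
\]
By Lemma \ref{l:coarse}, $\F(4Sg_x)\le CJ\sqrt S+4C_1S\,\Phi(2^JK,4C_1S)$. This proves \eqref{e:rec}.

\step{2} We now iterate. Put $A=\max(4C_1,4C_2^2)$, and fix $J$ so large that
\begin{equation}\label{e:J}
C_2A^\theta2^{-J(2-n\theta)}\le\tfrac12.
\end{equation}
Let $K_i=2^{Ji}K$, $S_i=A^iS$ and $N_i=(A2^{Jn})^iN$. Since $\Phi$ is nondecreasing in its second argument, $m$ applications of \eqref{e:rec} give
\[
\Phi(K,S)\le\sum_{i=0}^{m-1}C_2^{i+1}\Big(K_i^{-2}\rho(N_i)+JS_i^{-1/2}\Big)+C_2^m\Phi(K_m,S_m).
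\]
The $i$th summand is at most $C_22^{-i}(a_0K^{-2}\rho(N)+JS^{-1/2})$. By \eqref{e:Phi} and \eqref{e:J}, the last term is at most $C2^{-m}G(x,x)$. Let $m\to\infty$, and use the growth condition on $\rho$ to remove the factor $c_0^{-n-1}$ from $N$.
\end{proof}

\section{Proof of localization theorems for Gaussian manifolds}\label{s:gauss}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:harris}}
In this subsection constants may depend on $\beta$.

\begin{proof}[Proof of Theorem \ref{t:harris}]
Apply Proposition \ref{p:main} with $\rho(N)=a(N\vee1)^\theta$. By \eqref{e:T} and \eqref{e:Phi}, for $S\ge1$ the probability in question is at most $C(S^\theta K^{n\theta-2}+S^{-1/2})$. Take $S=K^{2(2-n\theta)/(1+2\theta)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{e:T} it suffices to prove \eqref{e:main} for $T_x(K)$. Markov's inequality then gives \eqref{e:tail}, and hence the moments of order $p<2$. The lower bound with $K=L$ excludes $p\ge2$.

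\step{1} We prove the upper bound. Let $N>0$ and $\ell=\lceil\sqrt N\rceil$. If $\Box_\ell(x)\subset\Lambda$, then by \eqref{e:green} it supplies at least $N$ sites with $R(x,y)\le C\log(2+N)$. Otherwise it contains some $y\notin\Lambda$, and $G(x,x)=R(x,y)\le C\log(2+N)$. So Proposition \ref{p:main} applies with $\rho(N)=C\log(2+N)$ and $\theta=1/n$. It gives
\begin{equation}\label{e:planar}
\Phi(K,S)\le C(n,c_0)\Big(K^{-2}\log(2+SK^n\beta^{-2})+S^{-1/2}\Big).
\end{equation}
With $S=K^4$ we obtain $T_x(K)\le C\log(1+K)$. Also $T_x(K)\le2nG(x,x)\le C\log(1+L)$ by \eqref{e:ward} and \eqref{e:green}.

\step{2} For the lower bound we introduce a local linear statistic. Let $1\le\ell\le L$ be an integer, $B=\Box_\ell(x)$ and $\sigma=G_\ell(x,x)$. Let $u_y=G_\ell(y,x)e_1$, which vanishes outside $B$. Put $h=G^{-1}u$ and $X=h\cdot\psi$. On $B$ we have $h=\ind_{\{x\}}e_1$, so $h\cdot Gh=\sigma$. By \eqref{e:ward},
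\begin{equation}\label{e:X}
\Ex\la X^2\ra=\Ex\la X\psi_x^1\ra=2\sigma.
\end{equation}

Let $\mu^\circ$ and $Z^\circ$ be the quenched measure and partition function with the potentials on $B$ removed. For $v$ supported in $B$, the ratio $W(v)=Z(v)/Z^\circ$ is the $\mu^\circ$-average of $\exp(\beta\sum_{y\in B}V_y(\varphi_y+v_y))$. Jensen's inequality gives $\Ex W(v)^{\pm4}\le e^{8\beta^2|B|}$. By \eqref{e:tilt} and H\"older's inequality,
\[
\Ex\la e^{\pm X}\ra=e^\sigma\,\Ex\big[W(u)W(-u)W(0)^{-2}\big]\le e^{\sigma+8\beta^2|B|}.
\]
It follows that $(\Ex\la X^4\ra)^{1/4}\le C\ell^2$.

\step{3} Step 1 gives $\Q(|\psi_x|>r)\le Cr^{-2}\log(1+r)$ for $r\ge1$. Hence
\[
\big(\Ex\la|\psi_x|^{4/3}\ind\{|\psi_x|>K\}\ra\big)^{3/4}\le CK^{-1/3}.
\]
Split $\Ex\la X\psi_x^1\ra$ according to whether $|\psi_x|\le K$. By \eqref{e:X} and H\"older's inequality,
\[
2\sigma\le\sqrt{2\sigma T_x(K)}+C\ell^2K^{-1/3}.
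\]
Take $\ell=L\wedge\lceil K^{1/7}\rceil$. For $K$ at least a constant $K_0$, the last term is at most $\frac14\le\sigma$. Then $T_x(K)\ge\sigma/2\ge c\log(1+K\wedge L)$. For $1\le K\le K_0$ we have $T_x(K)\ge K_0^{-2}T_x(K_0)\ge c$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:profile}}
We separate a Gaussian part of $\varphi_x$. We then repeat the comparison of Section \ref{s:scales} with sharp constants, to show that this part accounts for all the fluctuations. Constants here do not depend on $\beta$, and $o(\cdot)$ refers to $\beta\downarrow0$. Put
\[
\lambda=\log\tfrac1\beta,\quad \ell_0=\lceil(\beta\lambda)^{-1}\rceil,\quad \ell_1=\lceil\lambda^n/\beta\rceil,\quad B=\{y:3\ell_0<\|y-x\|\le\ell_1\}.
\]

\step{1} For $y\in B\cup\{x\}$, let $\eta_y(\varphi)$ be the average of $\varphi$ under the exit law from $\Box_{\ell_0}(y)$ of simple random walk started at $y$. These boxes and their boundaries lie in $\Lambda$ for small $\beta$. By the Markov property of $P_0$, the vector $\varphi_y-\eta_y(\varphi)$ is independent of the field outside the box and has law $N(0,s_0^2I)$. By \eqref{e:green}, $s_0^2=s^2+o(\lambda)$.

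For $y\in B$ the vectors $\varphi_x-\eta_x$, $\varphi_y-\eta_y$ and $\eta_y-\eta_x$ are independent under $P_0$. Each coordinate of $\eta_y-\eta_x$ therefore has variance $R(x,y)-2s_0^2$, which is $o(\lambda)$ by \eqref{e:green}. Using \eqref{e:ward}, we get uniformly in $y\in B$
\begin{equation}\label{e:eta}
\operatorname{Var}_{P_0}(\varphi^i_y-\eta^i_x(\varphi))=s^2+o(\lambda),\qquad \Ex\la|\eta_y(\psi)-\eta_x(\psi)|^2\ra=o(\lambda).
\end{equation}

Let $\mu^y$ be the quenched measure with the potentials on $\Box=\Box_{\ell_0}(y)$ removed. Then $\mu$ is proportional to $W\mu^y$, where $W=\exp(\beta\sum_{z\in\Box}V_z(\varphi_z)-\beta^2|\Box|/2)$. Thus
\begin{equation}\label{e:tv}
\Ex\|\mu-\mu^y\|_{\rm TV}\le2\Ex\int|W-1|\,d\mu^y\le2\big(e^{\beta^2|\Box|}-1\big)^{1/2}=o(1).
\end{equation}
Under $\mu^y$ the vector $\varphi_y-\eta_y(\varphi)$ still has law $N(0,s_0^2I)$ and is independent of $\eta_y(\varphi)$.

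\step{2} Fix $A\ge1$, put $K=As$, and define $\bar g$ from $B$ and $K$ as in Lemma \ref{l:amp}. By Step 1, $\Ex\la\bar g(\psi)\ra$ differs by $o(1)$ from the average over $k\in[-c_0,c_0]^n$ of
\[
1-e^{-|k|^2/A^2}\,\Ex\la\cos(k\cdot\eta_x(\psi)/K)\ra.
\]
The average of $|k|^2$ is $2nb$. Consequently
\begin{equation}\label{e:low}
\Ex\la\bar g(\psi)\ra\ge2nbA^{-2}-CA^{-4}+e^{-n}\,\Ex\la g(\eta_x(\psi)/K)\ra-o(1).
\end{equation}

\step{3} We prove the matching bound
\begin{equation}\label{e:up}
\limsup_{\beta\downarrow0}\Ex\la\bar g(\psi)\ra\le2nbA^{-2}.
\end{equation}
Take $S=\lambda$, $J=\lceil\log_2\lambda\rceil$ and $K'=2^JK$. By \eqref{e:g},
\[
g(\eta_x(\psi)/K')\le2g(\psi_x/K')+2b|\psi_x-\eta_x(\psi)|^2/K'^2.
\]
Lemmas \ref{l:coarse} and \ref{l:gain}, followed by \eqref{e:planar}, give
\begin{equation}\label{e:small}
\F\big(2S\,g(\eta_x(\psi)/K)\big)\le CJ\sqrt S+CS\lambda K'^{-2}+4C_1S\,\Phi(K',4C_1S)=o(S).
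\end{equation}

Fix $\delta\in(0,1)$. We have $\bar g\le(1+\delta)Q+(1+\delta^{-1})g(\eta_x(\psi)/K)$, where
\[
Q(\psi)=\frac b{K^2|B|}\sum_{y\in B}|\psi_y-\eta_x(\psi)|^2.
\]
By \eqref{e:eta}, $E_0Q(\varphi-E_0\varphi)=nbA^{-2}+o(1)$. Lemma \ref{l:amp} applies for small $\beta$, because $\beta^2|B|\ge\lambda^{2n}$ while $SK^n=O(\lambda^{1+n/2})$. Use it with $r=\delta$ and $t\downarrow0$. By Lemma \ref{l:gain} and \eqref{e:small},
\[
\Ex\la\bar g(\psi)\ra\le4(1+\delta)\frac{\F(\delta S\bar g)}{\delta S}\le(1+\delta)^2\,2nbA^{-2}+o(1).
\]
Since $\delta$ is arbitrary, \eqref{e:up} follows.

\step{4} Combine \eqref{e:low} and \eqref{e:up} with the bound $g(z/A)\ge cA^{-2}(|z|^2\wedge1)$. This gives
\[
\limsup_{\beta\downarrow0}\Ex\la|\eta_x(\psi)/s|^2\wedge1\ra\le CA^{-2}.
\]
Since $A$ is arbitrary, the left side is zero. By \eqref{e:tv} the same holds for $\mu^x$. Fixing a suitable value of the second sample, we find a point $z_*$, depending on the environment, with
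\[
\Ex\int\big(|\eta_x(\varphi)-z_*|^2/s^2\big)\wedge1\;d\mu^x\to0.
\]
Under $\mu^x$, the law of $(\varphi_x-z_*)/s$ is the convolution of $N(0,(s_0/s)^2I)$ with the law of $(\eta_x(\varphi)-z_*)/s$. It therefore converges to $N(0,I)$ in total variation, in probability. By \eqref{e:tv} this is also true under $\mu$. In particular $(\md_x-z_*)/s\to0$ in probability, and the theorem follows.\qed

\subsection{Proof of Theorem \ref{t:rough}}
Let $B=\Box_L(0)$, $K=2L^\zeta$ and $u_y=\min(1,(2-\|y\|/L)_+)e_1$. The Dirichlet energy $u\cdot G^{-1}u$ is bounded uniformly in $L$. Put
\[
Y=\log Z(Ku)+\log Z(-Ku)-2\log Z(0).
\]
By \eqref{e:tilt} and the Cauchy--Schwarz inequality, $Y\ge-CK^2$. Since $\Ex Y=0$, we get $\Ex|Y|\le CK^2$. The bound $\Ex Z^{\pm1}\le e^{\beta^2|\Lambda|/2}$ gives $(\Ex Y^2)^{1/2}\le CL^2$.

Let $\chi(z)=\prod_i\big(\frac{\sin(c_0z_i/2)}{c_0z_i/2}\big)^2$. Its Fourier transform is bounded and supported in $[-c_0,c_0]^n$. By the assumption on $\nu$, each translate of $\chi(\cdot/K)$ has squared norm at most $CK^n$ in the Cameron--Martin space of $V_y$. So for $j\in\Z$ there is a centered variable $\xi_j$, jointly Gaussian with $V$, such that
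\[
\Ex[\xi_jV_y(z)]=\ind\{y\in B\}\chi(z/K+je_1),\qquad \Ex\xi_j^2\le CK^nL^2.
\]
Put $p_j=|B|^{-1}\sum_{y\in B}\Ex\la\chi(\varphi_y/K+je_1)\ra$. Gaussian integration by parts and stationarity give
\[
\Ex[\xi_jY]=\beta|B|(p_{j+1}+p_{j-1}-2p_j).
\]
Split the left side according to whether $|\xi_j|$ exceeds $4\sqrt{\log L}$ standard deviations. The two bounds on $Y$ yield
\[
|p_{j+1}+p_{j-1}-2p_j|\le\varepsilon:=CK^{2+n/2}L^{-1}\sqrt{\log L},
\]
and $\varepsilon\to0$ by the choice of $\zeta$. Hence $p_j+p_{-j}\ge2p_0-\varepsilon j^2$. Since $p_j\ge0$ and $\sum_jp_j\le C$, this forces $p_0\to0$. As $\chi\ge c$ on the unit ball, the average of $\Q(|\varphi_y|\le2L^\zeta)$ over $y\in B$ tends to zero. The theorem now follows from \eqref{e:tail}.\qed

\section{Proof of localization theorems for lattice models}\label{s:lattice}

We work in the setting of Definition \ref{d:lattice}. Constants may depend on $\beta$, the law of $\omega_v$, and $d,n,a$, but not otherwise on $P_0$.

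\subsection{The environment near a sample}
The following lemma replaces Gaussian integration by parts.

\begin{lemma}\label{l:cov}
There is a function $f:\R\to[-1,1]$ with $\Ex f(\omega_v)=0$ such that for every site $v$ and every deterministic set $\mathsf A$ of configurations,
\[
\Ex[f(\omega_v)\mu(\mathsf A)]\ge c\,\Ex[\mu(v\in\Gamma)\mu(\mathsf A^c)]-C\,\Ex\,\mu(\{v\in\Gamma\}\cap\mathsf A^c).
\]
\end{lemma}

\begin{proof}
Choose $-r<r_0<r$ so that $p_-=\Pr(-r\le\omega_v\le r_0)$ and $p_+=\Pr(r_0<\omega_v\le r)$ are positive. Let $f=p_-\ind_{(r_0,r]}-p_+\ind_{[-r,r_0]}$ and $\kappa(w)=\Ex[f(\omega_v)\ind\{\omega_v>w\}]$. Then $\kappa$ is nonnegative, vanishes outside $[-r,r]$, and has integral $\Ex[\omega_vf(\omega_v)]>0$.

Fix the environment away from $v$. Write $\Ex_v$ for the average over $\omega_v$, and $\mu_w$ for the quenched measure when $\omega_v=w$. With $\mathsf I=\{v\in\Gamma\}$,
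\[
\Ex_v[f(\omega_v)\mu(\mathsf A)]=\int\kappa(w)\,\partial_w\mu_w(\mathsf A)\,dw=\beta\int\kappa(w)\big[\mu_w(\mathsf I)\mu_w(\mathsf A^c)-\mu_w(\mathsf I\cap\mathsf A^c)\big]dw.
\]
For $|w|\le r$, the ratio $\mu/\mu_w$ lies between $e^{-\beta(|\omega_v|+r)}$ and $e^{\beta(|\omega_v|+r)}$. Hence
\[
\Ex_v[\mu(\mathsf I)\mu(\mathsf A^c)]\le C\mu_w(\mathsf I)\mu_w(\mathsf A^c),\qquad \Ex_v\,\mu(\mathsf I\cap\mathsf A^c)\ge c\,\mu_w(\mathsf I\cap\mathsf A^c).
\]
Substitute these bounds and average over the rest of the environment.
\end{proof}

For a finite set $U$ of sites put $\Sigma(U)=\sum_{v\in U}f(\omega_v)$. For deterministic $U$, Hoeffding's lemma gives
\begin{equation}\label{e:hoeff}
\Ex e^{t\Sigma(U)}\le e^{t^2|U|/2},\qquad t\in\R.
\end{equation}

\subsection{Proof of Theorem \ref{t:lattice}}
Put $m_x(K)=\Q(\|\psi_x\|>K)$. By \eqref{e:median} it suffices to bound $m_x$.

\begin{proposition}\label{p:lat}
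For every lattice manifold, $x\in\Lambda$, $K,K'\ge1$, and every $B\subset\Lambda$ with $N\ge1$ elements,
\[
m_x(2K)\le\frac CN\sum_{y\in B}\Q(\|\varphi_y-\varphi_x\|>K)+C\sqrt{\frac{K^n\log(2NK')}N}+CK^nN\,m_x(K').
\]
\end{proposition}

\begin{proof}
For $z\in\Z^n$ let $U_z=\{(y,k):y\in B,\ \|k-z\|\le K\}$. We bound $\Ex\la\Sigma(U_{\varphi_x})\ra$ from both sides.

\step{1} Apply Lemma \ref{l:cov} with $v=(y,k)$ and $\mathsf A=\{\|\varphi_x-k\|\le K\}$. Summing over $y\in B$ and $k\in\Z^n$ gives
\begin{align}
\Ex\la\Sigma(U_{\varphi_x})\ra&\ge\sum_{y\in B}\Big(c\,\Q(\|\varphi_y-\varphi'_x\|>K)-C\,\Q(\|\varphi_y-\varphi_x\|>K)\Big)\notag\\
&\ge cNm_x(2K)-C\sum_{y\in B}\Q(\|\varphi_y-\varphi_x\|>K),\label{e:bias}
\end{align}
where the second line uses the triangle inequality.

\step{2} We show that resampling one column $\omega_{(y,\cdot)}$ rarely moves $\varphi_x$ far. Let $\tilde\mu$ be the quenched measure after resampling, and $\mu^\circ$ the one with the column set to zero. Write $w(\varphi)=\beta\omega_{(y,\varphi_y)}$, so that $\mu(\varphi)=\mu^\circ(\varphi)e^{w(\varphi)}/\mu^\circ(e^w)$. Let $\Ex_y$ average over the column.

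Since $1/\mu^\circ(e^w)\le\mu^\circ(e^{-w})$, the Cauchy--Schwarz inequality gives $\Ex_y\mu(\varphi)\le C\mu^\circ(\varphi)$. By Jensen's inequality,
\[
\Ex_y[\mu(\varphi)\mu(\varphi')]\ge\mu^\circ(\varphi)\mu^\circ(\varphi')\exp\big(2\beta\Ex\omega_v-2\log\Ex e^{\beta\omega_v}\big).
\]
The old and new columns are independent. Therefore
\begin{equation}\label{e:resample}
\Ex[\mu\otimes\tilde\mu]\le C\,\Ex[\mu^\circ\otimes\mu^\circ]\le C\,\Ex[\mu\otimes\mu]
\end{equation}
as measures on pairs of configurations.

\step{3} Resample the columns over $B$ one at a time. This produces $N+1$ environments, of which the first is the original one. Let $\varphi^{(0)},\dots,\varphi^{(N)}$ be conditionally independent samples from their quenched measures. By \eqref{e:resample} and a union bound, $\|\varphi^{(0)}_x-\varphi^{(N)}_x\|\le NK'$ outside an event of probability at most $CNm_x(K')$.

The sample $\varphi^{(N)}$ is independent of the original columns over $B$. So \eqref{e:hoeff} gives
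\[
\Ex\max_{\|z-\varphi^{(N)}_x\|\le NK'}|\Sigma(U_z)|\le C\sqrt{NK^n\log(2NK')}.
\]
On the exceptional event use $|\Sigma(U_z)|\le CNK^n$. Thus
\[
\Ex\la\Sigma(U_{\varphi_x})\ra\le C\sqrt{NK^n\log(2NK')}+CN^2K^nm_x(K').
\]
Comparing with \eqref{e:bias} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lattice}]
In each case we derive an inequality of the form
\begin{equation}\label{e:boot}
m(2K)\le CK^{-\alpha}\sqrt{\log(2KK')}+CK^{n+d}m(K'),\qquad K,K'\ge1.
\end{equation}

For (a), take $m=m_x$ and $\alpha=\frac{d-n}2$. Let $B$ be the graph ball of radius $K/a$ around $x$. If $B\not\subset\Lambda$, then $\varphi_x$ is within $K$ of a fixed boundary value, so $m(2K)=0$. Otherwise Proposition \ref{p:lat} applies with $cK^d\le N\le CK^d$, and its first term vanishes. This gives \eqref{e:boot}.

For (b), take $m=|\Lambda|^{-1}\sum_xm_x$ and $\alpha=\frac{d-n}{d+2}$. Let $\mathcal E=\sum\|\varphi_y-\varphi_z\|$, summed over edges meeting $\Lambda$. By Jensen's inequality,
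\[
a^{-1}\Ex\la\mathcal E\ra\le\Ex\log\la e^{\mathcal E/a}\ra\le\log E_0e^{\mathcal E/a}+|\Lambda|\big(\log\Ex e^{\beta\omega_v}-\beta\Ex\omega_v\big)\le C|\Lambda|.
\]
Let $\ell\ge1$ be an integer. When $\Box_\ell(x)\subset\Lambda$, apply Proposition \ref{p:lat} with $B=\Box_\ell(x)$. For each $z\in\Box_\ell(0)$, the sum of $\|\varphi_{x+z}-\varphi_x\|$ over these $x$ is at most $d\ell\mathcal E$. Each remaining $x$ is joined to some $x^*\notin\Lambda$ by a straight segment of length less than $\ell$. For such $x$ we have $m_x(2K)\le2\Q(\|\varphi_x-\varphi_{x^*}\|>K)$, and the sum of $\|\varphi_x-\varphi_{x^*}\|$ over them is at most $2\ell\mathcal E$. Markov's inequality now gives
\[
m(2K)\le C\ell/K+C\sqrt{K^n\ell^{-d}\log(2\ell K')}+CK^n\ell^dm(K').
\]
The choice $\ell=\lceil K^{(n+2)/(d+2)}\rceil$ yields \eqref{e:boot}. Taking $\ell=L+1$, so that every $x$ is of the second kind, also shows that $m(2K)\le CL/K$.

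It remains to solve \eqref{e:boot}. Put $w(K)=K^{-\alpha}\sqrt{\log K}$ and $\Theta=\sup_{K\ge2}m(K)/w(K)$. This is finite: in (a) $m$ eventually vanishes, and in (b) $m(2K)\le CL/K$ with $\alpha<1$. Take $K'=K^p$ with $p\alpha=n+d+\alpha+1$. Then \eqref{e:boot} gives
\[
m(2K)\le(C+C\Theta/K)\,w(2K),\qquad K\ge2.
\]
Using $m\le1$ for $K$ below a large constant, we obtain $\Theta\le C+\Theta/2$. Hence $\Theta\le2C$.
\end{proof}

\subsection{Proof of Theorem \ref{t:paths}}
For a planar curve, the bias and the fluctuations in a square are of the same order. We gain a small factor by using thin tubes instead. This is possible because a Lipschitz curve is nearly straight on most scales, an idea familiar from the work of Jones \cite{Jon}.

We may assume that $K$ is large. We may also assume $N>K$, since both paths contain the origin. Let $J=\lfloor\frac12\log_2(K/5)\rfloor$ and $\delta=J^{-1/2}$.

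\step{1} We find a good scale. Let $\gamma:[0,\infty)\to\R^2$ traverse the path at unit speed and stay constant after time $N$. Let $\gamma_j$ be its linear interpolation at the multiples of $2^j$. The derivative $\dot\gamma_j$ is the average of $\dot\gamma$ over dyadic intervals of length $2^j$. By orthogonality, the numbers $e_j=\|\dot\gamma_j-\dot\gamma_{j+1}\|_{L^2}$ satisfy $\sum_je_j^2\le N$.

For a dyadic interval $I$ of length $2^j$, put $d_I=\sup_I|\gamma-\gamma_j|\le2^j$. Define $b_j\ge0$ by $b_j^2=2^{-j}\sum_{|I|=2^j}d_I^2$. If $|I|=2^{j+1}$ and $I$ has halves $I',I''$, then
\[
d_I\le\max(d_{I'},d_{I''})+|I|^{1/2}\|\dot\gamma_j-\dot\gamma_{j+1}\|_{L^2(I)}.
\]
Hence $b_{j+1}\le2^{-1/2}b_j+e_j$. Since $b_0=0$, it follows that $\sum_jb_j^2\le CN$. So there is a deterministic $j\in[J,2J]$ with $\Ex\la b_j^2\ra\le C\delta^2N$.

Put $\ell=2^j$, so that $\delta\ell\ge1$ and $5\ell\le K$. Let $I_i=[(i-1)\ell,i\ell]$ for $1\le i\le m$, where $m=\lceil N/\ell\rceil\le2N/\ell$. By the Cauchy--Schwarz inequality,
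\begin{equation}\label{e:flat}
\Ex\Big\la\sum_{i=1}^md_{I_i}\Big\ra\le C\delta N.
\end{equation}

\step{2} We build a tube around the path. Let $z_i$ be a point of $\delta\ell\,\Z^2$ nearest to $\gamma(i\ell)$, chosen by a fixed rule. Let $r_i$ be the smallest multiple of $\delta\ell$ that is at least $d_{I_i}+\delta\ell$. Define $U(\Gamma)$ to be the set of lattice points within distance $r_i$ of the segment $[z_{i-1},z_i]$ for some $i$. It has three properties.
\begin{itemize}[leftmargin=18pt]
\item It contains $\Gamma$, and each of its points is within distance $5\ell\le K$ of $\Gamma$.
\item Its size is at most $C\ell\sum_ir_i$, so $\Ex\la|U(\Gamma)|\ra\le C\delta\ell N$ by \eqref{e:flat}.
\item It takes at most $(C/\delta)^{3m}$ values. Indeed, given $z_{i-1}$ there are at most $(C/\delta)^3$ choices of $(z_i,r_i)$.
\end{itemize}

\step{3} Apply Lemma \ref{l:cov} with $\mathsf A=\{v\in U(\Gamma)\}$ and sum over $v$. The negative terms vanish because $\Gamma\subset U(\Gamma)$. Thus
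\[
\Ex\la\Sigma(U(\Gamma))\ra\ge c\,\Ex\la|\Gamma\setminus U(\Gamma')|\ra\ge c\,\Ex\big\la\#\{v\in\Gamma:\operatorname{dist}(v,\Gamma')>K\}\big\ra.
\]
On the other hand, \eqref{e:hoeff} and Jensen's inequality give
\[
\Ex\max_U\big(t\Sigma(U)-t^2|U|/2\big)\le3m\log(C/\delta),
\]
where $U$ ranges over the possible tubes. For every $t>0$ we therefore have
\[
\Ex\la\Sigma(U(\Gamma))\ra\le Ct\delta\ell N+\frac{CN}{t\ell}\log(C/\delta).
\]
Optimizing over $t$ gives $CN\sqrt{\delta\log(C/\delta)}$, which is at most $CN(\log K)^{-1/5}$. This completes the proof.\qed

\end{document}
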